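\documentclass[11pt,letterpaper,fleqn]{article}
\usepackage[letterpaper,textwidth=6.7in,textheight=9.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T^2}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\BB}{\mathbb B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\title{Prescribed particle maps and the two-point problem for\\
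two-dimensional incompressible Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-point problem of ideal hydrodynamics asks for an unforced Euler
flow that carries each fluid particle to a prescribed position in unit
time. It is solved on the flat two-torus up to a set of arbitrarily
small area: outside such a set, every smooth area-preserving
diffeomorphism coincides exactly with the time-one map of a classical
solution. The diffeomorphism need not be close to the identity. It is
also shown that every continuous path of measure-preserving maps starting
at the identity is a uniform $L^2$ limit of particle maps of smooth
solutions. In particular, the exponential map of the kinetic energy metric
has dense image in $L^2$. The proof uses the fact that harmonic gradients
generate all divergence-free fields under brackets. The required
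time-dependent harmonic gradients are produced, without forcing, by rows
of concentrated vortices sliding in a thin strip. A weak additional
vorticity then removes the approximation error. Whether the exceptional
set can be taken empty remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

An ideal incompressible fluid on the torus $\T=\R^2/(2\pi\Z)^2$, subject
to no external force, obeys the Euler equations
\begin{equation}\label{eq:euler}
 u_t+(u\cdot\nabla)u+\nabla P=0,\qquad \Div u=0,
\end{equation}
with velocity $u$ and pressure $P$. The position $X_t(\xi)$ of the
particle that starts at $\xi$ is determined by
\begin{equation}\label{eq:particle}
 \partial_tX_t=u(t,X_t),\qquad X_0=\id.
\end{equation}
Each \emph{particle map} $X_t$ preserves area, and $t\mapsto X_t$ is a
geodesic of the kinetic energy metric on the group of area-preserving
diffeomorphisms \cite{Arnold}. The exponential map of this metric is
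$\exp u(0)=X_1$.

The question considered here is which maps occur as $X_1$. The
\emph{two-point problem} is to find, for a given area-preserving
diffeomorphism $\varphi$, a solution of \eqref{eq:euler} with
\begin{equation}\label{eq:twopoint}
 X_1=\varphi.
\end{equation}
Ebin and Marsden \cite{EbinMarsden} solved it for $\varphi$ close to the
identity in a Sobolev norm. For general $\varphi$ on a compact surface it
is the Surjectivity Problem in the list of Khesin, Misio{\l}ek and
Shnirelman \cite[\S5.2]{KMS}, who regard it as a hydrodynamic version of
the Hopf--Rinow theorem.

Two approaches to \eqref{eq:twopoint} have been developed. The first
minimises the action. In three dimensions a shortest path need not exist
\cite{Shnirelman85}, and the relaxed problem of Brenier \cite{Brenier}
is solved by generalised flows, in which particles may split. The second
approach studies $\exp$ itself. In two dimensions it is a Fredholm map of
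index zero with a quasiruled structure \cite{EMP,Shnirelman05}, and some
global consequences are drawn in \cite{MisiolekPreston}. These results do
not show that an arbitrary $\varphi$ can be reached, even approximately.
No earlier proof that the image of $\exp$ is dense in $L^2$ is known to
the author.

More is known when the fluid can be driven. Glass and Horsin
\cite{GlassHorsin}, building on Coron's use of potential flows
\cite{Coron}, steer a material curve approximately to a prescribed shape
by a boundary control. Nersesyan \cite{Nersesyan} steers the particle map
of the Navier--Stokes equations approximately by a finite-dimensional body
force. In the two-point problem there is no control, and only the initial
velocity can be chosen.

The first result, Theorem~\ref{thm:exact}, states that
\eqref{eq:twopoint} can be satisfied exactly outside a set of arbitrarily
small area, for every smooth $\varphi$. The second result,
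Theorem~\ref{thm:paths}, states that a Hamiltonian isotopy supported in a
horizontal band is approximated there, with all spatial derivatives and
uniformly in time, by smooth Euler flows that are irrotational in the
band. The third, Corollary~\ref{cor:dense}, states that particle maps of
smooth solutions are dense in $L^2$ among all continuous paths of
measure-preserving maps. Thus the unforced Euler equations impose no
condition on particle trajectories that is closed in this topology, apart
from incompressibility.

The starting point is the argument by which Shevyakov
\cite[\S5]{Shevyakov} restricts the local invariants of three-dimensional
Euler flow. It has two ingredients. The harmonic parts of the pressure
and of its time derivatives are not determined by the local state of the
fluid, so that harmonic gradients may be varied freely. Moreover,
harmonic gradients generate all divergence-free polynomial fields under
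Lie brackets. In \cite{Shevyakov} both statements concern Taylor
coefficients at one point and are used to exclude invariants. Here they
are used to construct solutions. The bracket statement implies that
time-dependent irrotational flows approximate every Hamiltonian isotopy
of a band. The freedom of the harmonic part is made global: any finite sum
of travelling harmonic waves is approximated by the velocity field of
vorticity that moves freely inside a thin strip.

The second step is the main difficulty, since vortices that drive the
fluid also drive each other. Each wave is therefore carried by long rows
of very strong vortices of alternating sign. Such a row is almost rigid,
and it is invisible from a fixed distance except for a small modulation of
its strengths. A large net circulation makes it slide at a prescribed
speed regardless of the forces on it. All its remaining modes are
hyperbolic, and a suitable choice of initial data keeps them small.

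Several tools are classical. The pairing of two harmonic exponentials to
obtain an arbitrary Fourier mode goes back to Calder\'on \cite{Calderon}.
The linearisation about a vortex row is of the kind used by von K\'arm\'an
\cite[\S156]{Lamb}. The exit-time argument is that of Wa\.zewski
\cite{Wazewski}, and the passage from point vortices to smooth vorticity
follows \cite{MP,ISG}.

Section~\ref{sec:results} fixes the notation and states the results.
Harmonic waves are treated in Section~\ref{sec:waves}, and a single row in
Section~\ref{sec:row}. The rows are assembled into Euler solutions in
Section~\ref{sec:realisation}. The approximation results are proved in
Section~\ref{sec:approx}, and the exact statement in
Section~\ref{sec:exact}.

\section{Particle maps of Euler flows}\label{sec:results}

\subsection{Velocity and vorticity}

Points are written as $z=x+\ii y$ and vectors as $u=u_1+\ii u_2$. The
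vorticity is $\omega=\curl u=\partial_xu_2-\partial_yu_1$, and it is
transported by $X_t$. The torus is cut along $y=0$. A \emph{band} is a
closed set $\{y_-\le y\le y_+\}$ with $0<y_-<y_+<2\pi$, and $Q$ denotes the
open square $(0,2\pi)^2$.

Two standard facts are used \cite{MajdaBertozzi,Yudovich}. Initial
velocities of class $C^\infty$, or $C^{q,1/2}$ with $q\ge2$, give unique
global solutions of the same class. The particle maps depend continuously
on the initial vorticity and the mean velocity, in the uniform norms and
uniformly for $0\le t\le1$.

Define
\[
 \kappa(z)=\frac1{4\pi\ii}\lim_{J\to\infty}
 \sum_{|n|\le J}\cot\frac{z+2\pi\ii n}{2}.
\]
This function is odd and $2\pi$-periodic. It has simple poles of residue
$1/(2\pi\ii)$ at the lattice points, and
$\kappa(z+2\pi\ii)=\kappa(z)-1/(2\pi)$. Expansion of the cotangents gives
\begin{equation}\label{eq:kernel}
 \kappa(z)=-\frac1{4\pi}-\frac1{2\pi}\sum_{k\ne0}
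 \frac{e^{\ii kz}}{1-e^{-2\pi k}},\qquad 0<\im z<2\pi.
\end{equation}
The mean of $\kappa$ on a horizontal line is therefore $-1/(4\pi)$ for
$0<\im z<2\pi$, and $+1/(4\pi)$ for $-2\pi<\im z<0$. The regular part
$\kappa_0(z)=\kappa(z)-\cot(z/2)/(4\pi\ii)$ is odd and holomorphic for
$|\im z|<2\pi$, and has zero horizontal mean.

For $\omega$ supported in a band put
\[
 \cK\omega(z)=\int\kappa(z-z')\,\omega(z')\dd A',
\]
with $y$ and $y'$ taken in $(0,2\pi)$. If $\int\omega=0$, the relation
\begin{equation}\label{eq:BS}
 \bar u=\cK\omega
\end{equation}
defines the divergence-free field on $\T$ with vorticity $\omega$ and with
$\int u=\int y\,\omega$. For a solution of \eqref{eq:euler} the integral
$\int u$ is constant. So is $\int y\,\omega$ while $\supp\omega$ avoids the
cut, because its derivative is $\int u_2\omega=0$. Hence \eqref{eq:BS}, if
imposed initially, holds as long as the vorticity avoids the cut.

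\subsection{Main results}

A \emph{disc} is a smoothly embedded closed disc. Area-preserving maps
are understood to preserve the area form, and hence the orientation.

\begin{theorem}[The two-point problem]\label{thm:exact}
Let $B\subset Q$ be a finite union of disjoint discs, and let $\varphi$ be a
smooth area-preserving embedding of a neighbourhood of $B$ into $Q$. For
every integer $q\ge2$ there is a solution of \eqref{eq:euler} with
$u(0)\in C^{q,1/2}(\T)$ such that $X_1=\varphi$ on $B$.

In particular, for every smooth area-preserving diffeomorphism $\varphi$ of
$\T$ and every $\varepsilon>0$ there is such a solution with $X_1=\varphi$
outside a set of area less than $\varepsilon$.
\end{theorem}

The second assertion follows from the first. The set
$Q\cap\varphi^{-1}(Q)$ is open and has full measure, so by Vitali's covering
theorem it contains finitely many disjoint discs covering all but area
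$\varepsilon$.

\begin{theorem}[Approximation of isotopies]\label{thm:paths}
Let $\Phi_t$, $0\le t\le1$, be the flow of a smooth time-dependent stream
function supported in a band $A$. For every $m$ and every $\varepsilon>0$
there is a smooth solution of \eqref{eq:euler}, irrotational on $X_t(A)$,
such that
\[
 \sup_{0\le t\le1}\|X_t-\Phi_t\|_{C^m(A)}<\varepsilon.
\]
\end{theorem}

For Borel maps of the torus put
$d(f,g)=\bigl(\int\operatorname{dist}(f,g)^2\bigr)^{1/2}$.

\begin{corollary}[Density of geodesics]\label{cor:dense}
Let $h_t$, $0\le t\le1$, be a $d$-continuous path of measure-preserving maps
of $\T$ with $h_0=\id$. For every $\varepsilon>0$ there is a smooth solution
of \eqref{eq:euler} with $\sup_td(X_t,h_t)<\varepsilon$. The time-one maps of
smooth solutions are $d$-dense in the set of all measure-preserving maps.
\end{corollary}

\subsection{Plan of the proofs}

The isotopy is first approximated by the flow of a finite sum $U$ of
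harmonic waves (Lemma~\ref{lem:brackets}). On a band, $U$ is the field of
finitely many vortex sheets that slide rigidly below the band
(Lemma~\ref{lem:sheets}). Each sheet is superposed on a row of $N$ strong
vortices. Proposition~\ref{prop:realisation} shows that, for large $N$, the
rows behave as intended as long as their unstable coordinates remain in a
ball, and that these coordinates can leave the ball only transversally. A
fixed-point argument then supplies initial data for which they do not
leave before $t=1$. This proves Theorem~\ref{thm:paths}.

Proposition~\ref{prop:realisation} allows additional vorticity in the band.
For Theorem~\ref{thm:exact}, the isotopy is arranged to rest at the
identity until shortly before $t=1$. During the long initial interval a
weak vorticity produces the small displacement needed to cancel the final
error. This vorticity and the unstable coordinates of the rows are
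determined together by Schauder's fixed-point theorem.

\section{Harmonic waves and their brackets}\label{sec:waves}

A \emph{wave field} is a vector field $U$ such that $\bar U$ is a finite sum
of terms
\begin{equation}\label{eq:wave}
 c\,e^{\ii k(z-vt)},\qquad c\in\C,\quad k\in\Z\setminus\{0\},\quad v\in\R.
\end{equation}
It is divergence-free and irrotational. Equivalently,
$\bar U=\sum_{k\ne0}c_k(t)e^{\ii kz}$, where the finitely many nonzero
coefficients are trigonometric polynomials with arbitrary real
frequencies.

\begin{lemma}[Generation by brackets]\label{lem:brackets}
Let $\Phi_t$ and $A$ be as in Theorem~\ref{thm:paths}. For every $m$ and
$\varepsilon>0$ there is a wave field whose flow is defined on $A$ for
$0\le t\le1$ and differs from $\Phi_t$ by less than $\varepsilon$ in $C^m(A)$.
\end{lemma}

\begin{proof}
Let $A'$ be a band containing $A$ in its interior, and put
$\zeta=e^{\ii z}$. The real and imaginary parts of $\zeta^k$, $k\ge1$, are
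stream functions of steady wave fields. With $\{f,g\}=f_xg_y-f_yg_x$,
\begin{equation}\label{eq:bracket}
 \{\zeta^k,\bar\zeta^{\,l}\}=-2\ii kl\,\zeta^k\bar\zeta^{\,l},\qquad k,l\ge1.
\end{equation}
The right sides span the polynomials in $\zeta,\bar\zeta$ multiplied by
$|\zeta|^2$. Since $\zeta$ maps $A'$ onto an annulus not containing the
origin, this span is dense in $C^\infty(A')$. The generator of $\Phi_t$ can
therefore be approximated in $L^1([0,1];C^{m+2}(A'))$ by a field that is
piecewise constant in time, each value being a finite sum
$W=\sum_j[Y_j,Z_j]$ of brackets of steady wave fields. By Gronwall's
inequality it suffices to approximate the flow of such a field.

Divide each interval of constancy into steps of length $\tau$. Within a
step follow, for each $j$ in turn, the fields $Y_j,Z_j,-Y_j,-Z_j$, each for
the flow parameter $\sqrt\tau$, with speeds chosen so that the total time
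is $\tau$. By Taylor's formula the resulting map is
$\id+\tau W+O(\tau^{3/2})$ in $C^{m+1}$ on compact subsets of the interior of
$A'$. The intermediate maps are $\id+O(\tau^{1/2})$. The discrete Gronwall
inequality shows that the composed flow converges to the required one in
$C^m(A)$, uniformly in time, as $\tau\to0$.

The field just constructed has $\bar U=\sum c_k(t)e^{\ii kz}$ with piecewise
constant coefficients. Fix $\tau$ and approximate these coefficients in
$L^1(0,1)$ by trigonometric polynomials. A further application of Gronwall's
inequality completes the proof.
\end{proof}

\begin{lemma}[Sliding sheets]\label{lem:sheets}
Let $U$ be a wave field and $A'$ a band. There are heights
$0<y_1<\dots<y_M$ below $A'$ and, for $2\le\nu\le M-1$, real speeds $v_\nu$
and real trigonometric polynomials $\rho_\nu$ of zero mean, such that on $A'$
\begin{equation}\label{eq:sheets}
 \bar U(t,z)=\sum_{\nu=2}^{M-1}\int_0^{2\pi}
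 \kappa(z-\ii y_\nu-v_\nu t-s)\,\rho_\nu(s)\dd s.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:kernel}, a sheet of height $y$, speed $v$ and density
$ae^{\ii ks}+\bar ae^{-\ii ks}$, $k\ge1$, contributes
\[
 -\frac{ae^{ky}}{1-e^{-2\pi k}}\,e^{\ii k(z-vt)}
 -\frac{\bar ae^{-ky}}{1-e^{2\pi k}}\,e^{-\ii k(z-vt)}.
\]
For two sheets with the same $k,v$ and different heights $y,y'$, the sums
$ae^{ky}+a'e^{ky'}$ and $ae^{-ky}+a'e^{-ky'}$ can be prescribed
independently. Each term \eqref{eq:wave} is thus produced by two sheets, and
all heights can be chosen distinct. Two further heights $y_1$ and $y_M$ are
added for later use.
\end{proof}

\section{A row of vortices}\label{sec:row}

Fix a real trigonometric polynomial $\rho$ of zero mean. Let $N$ be a large
even integer, and put $\Lambda=N^4$ and $x_j=2\pi j/N$ for $j\in\Z/N\Z$. A
\emph{row} consists of $N$ vortices with strengths and positions
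\begin{equation}\label{eq:row}
 \gamma_j=(-1)^j\Lambda+\frac\Gamma N+\frac{2\pi}N\rho(x_j),\qquad
 z_j=b+x_j+\delta_j,\qquad \sum_j\delta_j=0.
\end{equation}
The net circulation $\Gamma=\sum_j\gamma_j$ is required to satisfy
\begin{equation}\label{eq:beta}
 \Gamma=\beta\Lambda,\qquad 6\le|\beta|\le13.
\end{equation}
The number $b\in\C$ is the \emph{position} of the row, and the sequence
$\delta$ is its \emph{shape}.

For a sequence $f_j=\sum_n\hat f(n)e^{\ii nx_j}$, with $-N/2<n\le N/2$, define
\[
 \|f\|^2=\sum_nn^2|\hat f(n)|^2.
\]
This seminorm vanishes on constants. It satisfies $\|f\|\le N\max|f_j|$, and
$\max|\delta_j|\le C\|\delta\|$ for sequences of zero mean. If $f_j=g(x_j)$ for
a periodic function $g$, comparison with difference quotients gives
$\|f\|\le C\max|g'|$.

Throughout this section it is assumed that
\begin{equation}\label{eq:small}
 \|\delta\|\le\frac{C_*}{\Lambda N}
\end{equation}
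for a fixed number $C_*\ge1$, and that $N$ is sufficiently large in terms of
$C_*$ and the other fixed data. The constants $C$, $c$, and those implied by
$O(\cdot)$, do not depend on $N$ or $C_*$.

\subsection{The field at a distance}

\begin{lemma}[Sums along a row]\label{lem:sums}
Let $g$ be $2\pi$-periodic, holomorphic and bounded by one in a fixed strip
$|\im s|<d$, with mean $\langle g\rangle$ on the real axis. Then
\begin{equation}\label{eq:sums}
 \sum_j\gamma_j\,g(x_j+\delta_j)
 =\Gamma\langle g\rangle+\int_0^{2\pi}\rho g\dd s+O(C_*/N).
\end{equation}
\end{lemma}

\begin{proof}
The discrete Fourier coefficients of the sequences $g(x_j)$ and $g'(x_j)$
are $O(e^{-c|n|})$. Multiplication by $(-1)^j$ shifts the index $n$ by $N/2$.
Hence $\sum\gamma_jg(x_j)$ equals the first two terms of \eqref{eq:sums} up to
$O(\Lambda Ne^{-cN})$.

In the term linear in $\delta$, the alternating strengths contribute at most
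\[
 C\Lambda N\sum_{n\ne0}\frac{\|\delta\|}{|n|}\,e^{-c(N/2-|n|)}
 \le C\Lambda\|\delta\|.
\]
The other strengths have total absolute value $O(\Lambda)$ and contribute at
most $C\Lambda\|\delta\|$ as well. The Taylor remainder is
$O(\Lambda N\|\delta\|^2)$. Now apply \eqref{eq:small}.
\end{proof}

Take $g(s)=\kappa(z-b-s)$. At a fixed distance from the row, its field then
consists of three parts: the uniform flow $\mp\Gamma/(4\pi)$, with the minus
sign above the row; the field of the sheet $\rho$ at position $b$; and an
error $O(C_*/N)$. The horizontal mean of the field is exactly
$\mp\Gamma/(4\pi)$.

\subsection{The self-induced motion}

The singular part of the velocity that the row induces on its own vortices
is the sequence $S$ given by
\[
 \bar S_j=\frac1{4\pi\ii}\sum_{l\ne j}\gamma_l\cot\frac{z_j-z_l}2.
\]

\begin{lemma}[Hyperbolicity]\label{lem:hyperbolic}
Modulo constant sequences, $S=\sL\delta+g$ with $\|g\|\le C$. The operator
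$\sL$ on sequences of zero mean is real-linear, depends only on $N$ and
$\beta$, and is self-adjoint for the real inner product associated with
$\|\cdot\|$. It satisfies
\begin{equation}\label{eq:gap}
 \|\sL\delta\|\ge c_0\Lambda N\|\delta\|
\end{equation}
with an absolute constant $c_0>0$.
\end{lemma}

\begin{proof}
\emph{1. Expansion.} At $\delta=0$ the first two parts of $\gamma_l$
contribute nothing, because the cotangent is odd. For $0<k<N$,
\[
 \sum_{l\ne j}e^{\ii kx_l}\cot\frac{x_j-x_l}2=-\ii(N-2k)\,e^{\ii kx_j}.
\]
The part containing $\rho$ thus contributes the samples of a trigonometric
polynomial with bounded degree and bounded coefficients.

The term of $\bar S$ linear in $\delta$ that comes from the first two parts
of $\gamma_l$ is $\ii\sM\delta$, where
\[
 (\sM\delta)_j=\frac\Lambda{2\pi}\sum_{l\ne j}
 \Bigl((-1)^l+\frac\beta N\Bigr)
 \frac{\delta_j-\delta_l}{4\sin^2((x_j-x_l)/2)}.
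\]
The linear term containing $\rho$ has entries $O(N\|\delta\|)$, and the
Taylor remainder has entries $O(\Lambda N^3\|\delta\|^2)$. Their seminorms are
$O(N^2\|\delta\|)$ and $O(\Lambda N^4\|\delta\|^2)$. Both tend to zero by
\eqref{eq:small}, since $\Lambda=N^4$. The decomposition therefore holds with
$\sL\delta=-\ii\sM\bar\delta$, taken modulo constants.

\emph{2. Fourier blocks.} Fej\'er's identity gives
\[
 \sum_{l=1}^{N-1}\frac{1-\cos nx_l}{4\sin^2(x_l/2)}=\frac{n(N-n)}2,
 \qquad 0\le n\le N.
\]
Subtracting the value at $N/2$ from the value at $N/2+n$ gives
\[
 \sum_{l=1}^{N-1}(-1)^l\,\frac{1-\cos nx_l}{4\sin^2(x_l/2)}=-\frac{n^2}2,
 \qquad |n|\le N/2.
\]
Let $n'\equiv n+N/2\pmod N$, so that $|n|+|n'|=N/2$, and put
$e(n)=\beta|n|(N-|n|)/N$. In the orthonormal coordinates $|n|\hat\delta(n)$,
$n\ne0$, the operator $\sM$ splits into the blocks
\begin{equation}\label{eq:blocks}
 \frac\Lambda{4\pi}
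 \begin{pmatrix}e(n)&-|nn'|\\-|nn'|&e(n')\end{pmatrix}
 \quad(n,n'\ne0),\qquad
 \frac\Lambda{4\pi}\,\frac{\beta N}4\quad(n=N/2).
\end{equation}
In particular $\sM$ is self-adjoint.

\emph{3. The gap.} Put $\mu=|nn'|$, so that $\mu\ge N/4$. Since
$|e(n)|\le13|n|$, the $2\times2$ matrix in \eqref{eq:blocks} has norm at most
$14\mu$. Its determinant has modulus at least $\mu^2-169\mu\ge\mu^2/2$ for
large $N$. Both eigenvalues therefore have modulus at least $\mu/28\ge N/112$.
The scalar block is bounded below by \eqref{eq:beta}.

Finally, $\sM$ preserves real sequences. For real $\delta',\delta''$,
\[
 \sL(\delta'+\ii\delta'')=-\sM\delta''-\ii\sM\delta'.
\]
Thus $\sL$ is self-adjoint and has the same lower bound as $\sM$.
\end{proof}

The net circulation is essential in the last block of \eqref{eq:blocks}.
Without it, the mode $\delta_j=(-1)^j$ would be neutral and would propel the
row.

\section{Realisation of wave fields by Euler flows}\label{sec:realisation}

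\subsection{Concentrated vortices}

Fix a smooth radial function $\chi\ge0$ of integral one, supported in the
unit disc. A \emph{blob} of strength $\gamma\ne0$ and size $a$ is a vorticity
that initially equals $\gamma a^{-2}\chi((z-z_0)/a)$. Its \emph{centre} is
$c(t)=\gamma^{-1}\int z\,\omega$, and its \emph{radius} is the largest distance
from $c(t)$ to its support. The following form of the localisation theorem
of Marchioro and Pulvirenti \cite{MP} is proved with the higher moments used
in \cite{ISG}.

\begin{lemma}[Localisation]\label{lem:blob}
Given $\gamma$, $L$ and $0<r<1$, the following holds for all sufficiently
small $a$. Let a blob in the plane be transported, for $0\le t\le t_1\le1$, by
the sum of its own planar Biot--Savart field and a divergence-free field $F$.
Suppose that its radius remains at most $r$, and that $F$ has Lipschitz
constant at most $L$ on the disc of radius $r$ about $c(t)$. Then its radius
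remains at most $r/2$.
\end{lemma}

\begin{proof}
Measure $z$ from $c(t)$, and put $I_n=\gamma^{-1}\int|z|^n\omega$. The blob's
own field does not change $c$ or $I_2$. Hence $\dot I_2\le2LI_2$, which gives
$I_1\le Ca$ and $|\dot c-F(c)|\le Ca$.

After symmetrisation in $z,z'$, the contribution of the blob's own field to
$\dot I_{12}$ has an integrand bounded by a constant times
\[
 \frac{\bigl||z|^{10}-|z'|^{10}\bigr|\,|\im(\bar zz')|}{|z-z'|^2}
 \le C\bigl(|z|^9|z'|+|z'|^9|z|\bigr).
\]
Since $I_{11}\le I_9\le I_{12}^{3/4}$, it follows that
$\dot I_{12}\le CI_{12}+CaI_{12}^{3/4}$, and so $I_{12}\le Ca^4$.

Put $r_1=re^{-L}/4$, and consider a particle at distance $s\ge r_1$ from the
centre. The vorticity in $|z'|\le r_1/2$ gives it a radial velocity at most
$CI_1/r_1^2\le Ca$. The remaining vorticity has mass $O(a^4)$ and density
$O(a^{-2})$. The velocity it induces is at most
$C(a^4a^{-2})^{1/2}=Ca$. Thus $\dot s\le Ls+Ca$ whenever $s\ge r_1$, and
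$s\le(r_1+Ca)e^L\le r/2$ for small $a$.
\end{proof}

\subsection{The system of rows}

In the next statement the initial vorticity is a sum of a \emph{driving} part
$\omega_p$ and a \emph{background} $\omega^b$. Their transports by the Euler
flow are denoted by $\omega^c(t)$ and $\omega^b(t)$. The field $U^c$ is defined
by $\bar U^c=\cK\omega^c$.

\begin{proposition}[Realisation]\label{prop:realisation}
Let a wave field $U$, a band $A'$, an integer $m$ and $\varepsilon>0$ be given.
There are a closed Euclidean unit ball $\BB$ and a continuous family of smooth
vorticities $\omega_p$, $p\in\BB$, with zero integral and the following
property.

Let $\omega^b\in C^1$ be supported in $A'$, with $\int\omega^b=0$ and
$|\omega^b|\le1$. Consider the solution of \eqref{eq:euler} with
$\bar u(0)=\cK(\omega_p+\omega^b)$. There is a vector function $p(t)$ with
$p(0)=p$, of class $C^1$ in $t$ and continuous in $(t,p,\omega^b)$, where
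$\omega^b$ carries the uniform norm. If
\begin{equation}\label{eq:hypothesis}
 |p(t)|\le1,\qquad \supp\omega^b(t)\subset A'\qquad(0\le t\le t_1)
\end{equation}
for some $t_1\le1$, then on $[0,t_1]$:
\begin{enumerate}[label=(\alph*),nosep]
\item $\omega^c(t)$ is supported in a fixed band below $A'$, and
$\|U^c-U\|_{C^m(A')}\le\varepsilon$;
\item $\frac{\mathrm d}{\mathrm dt}|p(t)|^2>0$ whenever $|p(t)|=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{1. The rows.} Take $y_\nu,v_\nu,\rho_\nu$ from Lemma~\ref{lem:sheets},
and put $\rho_1=\rho_M=0$. The mean horizontal velocity between rows $\nu$ and
$\nu+1$ will be $V_\nu$, where
\[
 V_0=V_M=0,\qquad V_1=\Lambda,\qquad
 V_\nu=2v_\nu-V_{\nu-1}\quad(2\le\nu\le M-1).
\]
Define $v_1=V_1/2$, $v_M=V_{M-1}/2$ and $\Gamma_\nu=2\pi(V_{\nu-1}-V_\nu)$.
Up to bounded terms, $V_1,\dots,V_{M-1}$ are alternately $\Lambda$ and
$-\Lambda$. Each $\Gamma_\nu$ therefore satisfies \eqref{eq:beta} for large
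$N$. Moreover,
\begin{equation}\label{eq:means}
 \sum_\nu\Gamma_\nu=0,\qquad
 \frac1{4\pi}\Bigl(\sum_{\nu'>\nu}\Gamma_{\nu'}
 -\sum_{\nu'<\nu}\Gamma_{\nu'}\Bigr)=\frac{V_{\nu-1}+V_\nu}2=v_\nu.
\end{equation}

Row $\nu$ consists of $N$ blobs of size $a$, whose strengths are given by
\eqref{eq:row} with $\Gamma_\nu$ and $\rho_\nu$. Their centres, lifted
continuously to $\C$, define a position $b_\nu(t)$ and a shape $\delta_\nu(t)$.
Let $\delta$ be the list of all shapes, with the direct sum norm, and let $\sL$
be the direct sum of the operators of Lemma~\ref{lem:hyperbolic}. Write
$\delta=\delta^++\delta^-$ for the decomposition into the positive and negative
spectral subspaces of $\sL$. Put
\[
 \varrho=\frac{C_*}{2\Lambda N},\qquad p(t)=\delta^+(t)/\varrho,
\]
where $C_*$ is chosen in Step~4. The ball $\BB$ is the unit ball of the
positive subspace. The vorticity $\omega_p$ is defined by
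\[
 b_\nu(0)=\ii y_\nu,\qquad \delta^+(0)=\varrho p,\qquad \delta^-(0)=0.
\]
The stated continuity of $p(t)$ follows from that of the particle maps. The
parameters are chosen in the order $C_*$, $N$, $r$, $a$, where $r$ is the
bound on the radii introduced next.

\emph{2. Provisional bounds.} Let $10d$ be the least distance between any two
of the lines $y=y_\nu$, the cut and the band $A'$. Assume
\eqref{eq:hypothesis}, and consider a time interval starting at zero on which
\begin{equation}\label{eq:bootstrap}
 \|\delta^-\|\le\varrho,\qquad |b_\nu-\ii y_\nu-v_\nu t|\le d,\qquad
 \text{all blobs have radius at most }r.
\end{equation}
These inequalities are strict at $t=0$. It will be shown that they remain
strict, so that they hold on all of $[0,t_1]$. On the interval considered,
\eqref{eq:small} holds for each row and \eqref{eq:BS} holds for the total
vorticity.

\emph{3. Equations for the centres.} A blob does not move its own centre,
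because $\kappa$ is odd. Replacing the blobs by point vortices at their
centres changes the velocities of the centres, and $U^c$ in $C^m(A')$, by
amounts that tend to zero with $r$ when $N$ is fixed. Choose $r$ much smaller
than the distances between centres, and so small that these amounts are at
most $1/(\Lambda N^2)$.

Fix a row and omit its index. By \eqref{eq:means}, the mean flows of the other
rows add up to $v$ on this row. Hence
\begin{equation}\label{eq:centres}
 \dot z_j=S_j+v+\overline{f(t,z_j)}+O\bigl(1/(\Lambda N^2)\bigr).
\end{equation}
Here $f$ is the sum of three terms: the regular part
$\sum_l\gamma_l\kappa_0(z-z_l)$ of the row's own field; the conjugate
velocities of the other rows, with their horizontal means removed; and
$\cK\omega^b$. Each term is periodic and holomorphic for $|\im z-y_\nu|<3d$,
and has zero horizontal mean there. For the last term this uses
$\int\omega^b=0$ and the fact that the background lies entirely above the row.
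Lemma~\ref{lem:sums} bounds the first two terms by $C+O(C_*/N)$, and the third
is bounded because $|\omega^b|\le1$. Thus $|f|\le C$ for large $N$, with $C$
independent of $C_*$.

\emph{4. Shapes.} The sequence $f(t,b+x_j)$ has bounded seminorm, and it differs
from $f(t,z_j)$ by a sequence of seminorm $O(N\|\delta\|)$. Equation
\eqref{eq:centres} and Lemma~\ref{lem:hyperbolic} give
\[
 \dot\delta=\sL\delta+g,\qquad \|g\|\le C_1,
\]
where $C_1\ge1$ does not depend on $C_*$, provided $N$ is large. Choose
$C_*\ge1$ with $C_*\ge4C_1/c_0$. By \eqref{eq:gap},
\[
 \pm\frac12\frac{\mathrm d}{\mathrm dt}\|\delta^\pm\|^2
 \ge c_0\Lambda N\varrho^2-C_1\varrho>0
 \qquad\text{whenever }\|\delta^\pm\|=\varrho.
\]
With the upper sign this is (b). With the lower sign it shows that
$\|\delta^-\|$ cannot reach $\varrho$.

\emph{5. Positions.} Multiply \eqref{eq:centres} by $\gamma_j$ and sum over the
row. The terms $\gamma_jS_j$ cancel in pairs. Since $f$ has zero mean,
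Lemma~\ref{lem:sums} gives $\sum\gamma_jf(t,z_j)=O(1)$. Therefore
\[
 \frac{\mathrm d}{\mathrm dt}\sum_j\gamma_jz_j=\Gamma v+O(1).
\]
Up to a constant, $\sum\gamma_jz_j$ equals $\Gamma b+\sum\gamma_j\delta_j$, and
$|\sum\gamma_j\delta_j|\le C\Lambda\|\delta\|=O(C_*/N)$. Division by $\Gamma$
yields
\begin{equation}\label{eq:positions}
 b_\nu(t)=\ii y_\nu+v_\nu t+O(1/\Lambda).
\end{equation}
This improves the second bound in \eqref{eq:bootstrap}.

\emph{6. Radii and exterior field.} Near each blob, subtract its own planar
Biot--Savart field from the velocity. What remains is induced by distant
vorticity or by the smooth kernel $\kappa(z)-1/(2\pi\ii z)$. Its Lipschitz
constant on the disc of radius $r$ is bounded independently of $a$, $p$ and
$\omega^b$. Lemma~\ref{lem:blob} improves the third bound in
\eqref{eq:bootstrap} for small $a$. Hence \eqref{eq:bootstrap} holds on
$[0,t_1]$.

On a neighbourhood of $A'$, apply Lemma~\ref{lem:sums} to every row. The
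uniform flows cancel by \eqref{eq:means}. By \eqref{eq:positions} and
\eqref{eq:sheets}, the sheet fields add up to $\bar U+O(1/\Lambda)$. Cauchy's
estimates give $\|U^c-U\|_{C^m(A')}=O(C_*/N)$, which proves (a).
\end{proof}

\section{Approximation of particle maps}\label{sec:approx}

\subsection{The exit time}

In the setting of Proposition~\ref{prop:realisation}, let $\omega^b$ range over
a family with the following property:
\begin{equation}\label{eq:interior}
 \text{whenever \eqref{eq:hypothesis} holds on $[0,t_1]$, the set }
 \supp\omega^b(t_1)\text{ lies in the interior of }A'.
\end{equation}
Let $t_*$ be the largest time in $[0,1]$ such that $|p(t)|\le1$ on $[0,t_*]$. By
\eqref{eq:interior} and continuity in time, \eqref{eq:hypothesis} holds on
$[0,t_*]$. By (b), $|p(t)|<1$ for $t<t_*$, and if $t_*<1$ then $|p(t)|>1$
immediately after $t_*$. Consequently $t_*$ is a continuous function of
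$(\omega^b,p)$. With $\pi_\BB$ the radial retraction onto $\BB$, the map
\begin{equation}\label{eq:exitmap}
 \cE(\omega^b,p)=\pi_\BB\bigl(p-p(t_*)\bigr)\in\BB
\end{equation}
is continuous as well.

\begin{lemma}[No exit]\label{lem:exit}
If $\cE(\omega^b,p)=p$, then $t_*=1$.
\end{lemma}

\begin{proof}
If $|p|=1$, then $t_*=0$ and $\cE(\omega^b,p)=0\ne p$. Hence $|p|<1$, and the
fixed-point equation reads $p-p(t_*)=p$. Thus $p(t_*)=0$, whereas $t_*<1$ would
give $|p(t_*)|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Let $A'$ be a band containing $A$ in its interior. By Lemma~\ref{lem:brackets},
choose a wave field $U$ whose flow approximates $\Phi_t$ on $A$ and keeps $A$
inside the interior of $A'$. Apply Proposition~\ref{prop:realisation} with $m+1$
derivatives and $\omega^b=0$. Brouwer's theorem gives a fixed point of
$\cE(0,\cdot)$, and by Lemma~\ref{lem:exit} the corresponding solution satisfies
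(a) on $[0,1]$. This solution is smooth, and on $A'$ it is irrotational with
velocity $U^c$. As the error in (a) tends to zero, its particle maps converge in
$C^m(A)$ to the flow of $U$.
\end{proof}

\subsection{Measure-preserving maps}

The following extension property is standard.

\begin{lemma}[Extension]\label{lem:extension}
Let $O\subset Q$ be an open set diffeomorphic to $\R^2$, and let $B\subset O$ be
a finite union of disjoint discs. Every smooth area-preserving embedding of a
neighbourhood of $B$ into $O$ agrees on $B$ with the time-one map of a stream
function compactly supported in $O$.
\end{lemma}

\begin{proof}
By the disc theorem \cite{Palais}, the embedding agrees near $B$ with a compactly
supported diffeomorphism $f$ of $O$. The form $f^*\mathrm dA-\mathrm dA$ has zero
integral and compact support in the connected set $O\setminus B$. Moser's
argument \cite{Moser} corrects $f$ on that set so that it preserves area. By the
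theorems of Smale \cite{Smale} and Moser, the corrected map is joined to the
identity by a compactly supported area-preserving isotopy. Its generator has a
compactly supported stream function because $O$ is diffeomorphic to $\R^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Choose times $0=t_0<\dots<t_J=1$ such that $h_t$ varies by less than
$\varepsilon$ on each subinterval. Every measure-preserving map of the square is
an $L^2$ limit of permutations of the cells of dyadic grids, acting by
translations \cite{BrenierGangbo}. Choose a grid and permutations $\pi_n$ with
$\pi_0=\id$ and $d(\pi_n,h_{t_n})<\varepsilon$. Refine the grid until its cells
have diameter less than $\varepsilon$. In the interiors of the cells choose
translates of one disc that together cover all but area $\varepsilon^2$.

The passage from $\pi_n$ to $\pi_{n+1}$ permutes the contents of these discs. A
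cycle $c_1\mapsto c_2\mapsto\dots\mapsto c_s\mapsto c_1$ is performed by
exchanging the contents of $c_1$ with those of $c_2,c_3,\dots,c_s$ in turn. By
Lemma~\ref{lem:extension}, each exchange is realised by an isotopy supported in
an open set that meets no third disc. At every moment, the contents of all but at
most two discs lie in the cell assigned to them by $\pi_n$ or by $\pi_{n+1}$.
Performing these exchanges during $[t_n,t_{n+1}]$ gives a smooth isotopy $\Phi_t$,
with stream function compactly supported in $Q$, such that
$d(\Phi_t,h_t)\le C\varepsilon$ for all $t$.

Theorem~\ref{thm:paths}, applied to a band that contains the support and omits
area less than $\varepsilon^2$, gives $d(X_t,h_t)\le C\varepsilon$. For the last
assertion of the corollary, use the same construction with one permutation and
disregard the intermediate times.
\end{proof}

\section{Exact solution on a disc}\label{sec:exact}

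By Lemma~\ref{lem:extension}, it suffices to prove Theorem~\ref{thm:exact} for
$\varphi=\Phi_1$, where $\Phi_t$ is the flow of a stream function compactly
supported in $Q$. Choose convex discs $D,D_1,D_2\subset Q$, each contained in the
interior of the next, such that the interior of $D$ contains $B$ and this support.
Each $\Phi_t$ preserves the three discs. It will be shown that $X_1=\Phi_1$ on $D$
for some solution. In this section $\|\cdot\|_q$ denotes the norm of $C^{q,1/2}$ on
the relevant disc, and maps of discs are regarded as $\C$-valued.

\subsection{Auxiliary operators}

Let $\mathcal X$ be the space of divergence-free fields in $C^{q,1/2}(D)$. Extending
stream functions gives a bounded linear operator $E$ from $\mathcal X$ to
divergence-free $C^{q,1/2}$ fields supported in a fixed compact subset of the
interior of $D_1$, with $Ew=w$ on $D$. Extending a function and taking the gradient
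of its Newtonian potential gives a bounded operator
$R:C^{q-1,1/2}(D)\to C^{q,1/2}(D)$ with $\Div Rf=f$. Then
\[
 \Pi=I-R\Div
\]
is a bounded projection onto $\mathcal X$. These operators are chosen to be bounded
for the H\"older exponent $1/4$ as well.

For $w\in\mathcal X$ put $\omega^b=\curl Ew$. For an embedding $X:D_1\to Q$ define
\[
 F(X)(\xi)=\int\kappa\bigl(X(\xi)-X(\xi')\bigr)\,\omega^b(\xi')\dd A'.
\]
If $X$ is a particle map, then $\overline{F(X)}$ is the velocity induced by the
transported background at the point $X(\xi)$. Both $Ew$ and $y\,\omega^b$ have zero
integral, so \eqref{eq:BS} gives $\overline{F(\id)}=Ew$.

\begin{lemma}[Background velocity]\label{lem:background}
Let $X$ range over a family of embeddings of $D_1$ into a fixed compact subset of
$Q$, bounded in $C^{q,1/2}$ and with uniformly Lipschitz inverses. Then
$\|F(X)\|_q\le C\|w\|_q$. If $\|X-\id\|_q$ is sufficiently small, then
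\[
 \|F(X)-F(\id)\|_q\le C\|X-\id\|_q\,\|w\|_q.
\]
\end{lemma}

\begin{proof}
A change of variables gives
$F(X)=\bigl(\cK[(\omega^b/|\det DX|)\circ X^{-1}]\bigr)\circ X$. The function in
square brackets is compactly supported, with $C^{q-1,1/2}$ norm at most
$C\|w\|_q$. On differences of points of $Q$, the kernel $\kappa$ is $1/(2\pi\ii z)$
plus a holomorphic function. The first bound is therefore the Schauder estimate for
the Cauchy transform.

There is $r_0>0$ such that the first bound applies to all maps with
$\|X-\id\|_q\le r_0$. For each $\xi$, the function
$s\mapsto F(\id+s(X-\id))(\xi)$ is holomorphic in the disc
$|s|\le r_0/\|X-\id\|_q$. Cauchy's formula on the boundary of this disc, estimated in
$\|\cdot\|_q$, gives the second bound.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
\emph{1. Parameters.} Three small numbers $\theta$, $r$ and $\varepsilon$ are used.
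Reparametrise time so that $\Phi_t=\id$ for $t\le1-\theta$. This does not change the
set of maps $\Phi_t$. The constants $C$ below depend only on that set, on $q$ and on
the discs, and not on $\theta,r,\varepsilon$.

Take a band $A$ containing $D_2$, and a band $A'$ containing $A$ in its interior.
Apply Lemma~\ref{lem:brackets}, and then Proposition~\ref{prop:realisation} with a
sufficiently small error in $C^{q+3}(A')$. Whenever \eqref{eq:hypothesis} holds on
$[0,t_1]$, the flow $\Psi_t$ of $U^c$ is then defined on $D_2$, preserves area and
satisfies
\begin{equation}\label{eq:Psi}
 \|\Psi_t-\Phi_t\|_{C^{q+2}(D_2)}\le\varepsilon,\qquad 0\le t\le t_1.
\end{equation}
The background is $\omega^b=\curl Ew$, where $w$ belongs to
\[
 \mathcal X_r=\{w\in\mathcal X:\ \|w\|_q\le r\}.
\]
It has zero integral, and $|\omega^b|\le1$ for small $r$.

\emph{2. Motion relative to the driving flow.} On $D_1$ write
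$X_t=\Psi_t\circ\eta_t$. The maps $\eta_t$ preserve area, and
\[
 \partial_t\eta_t=(D\Psi_t\circ\eta_t)^{-1}\,\overline{F(\Psi_t\circ\eta_t)},
 \qquad \eta_0=\id.
\]
As long as $\|\eta_t-\id\|_q$ is below a fixed small constant, $\eta_t(D_1)$ lies in
$D_2$, and Lemma~\ref{lem:background} bounds the right side by $Cr$. For small $r$, a
continuity argument gives
\[
 \|\eta_t-\id\|_q\le Cr,\qquad 0\le t\le t_1.
\]
The background thus remains in $\Psi_t(D_2)$, which lies in the interior of $A'$.
This verifies \eqref{eq:interior}, so the exit time $t_*$ and the map
\eqref{eq:exitmap} are continuous.

For $t\le1-\theta$, the map $\Psi_t$ is $\varepsilon$-close to the identity. The
second bound of Lemma~\ref{lem:background} then gives
$\|\partial_t\eta_t-Ew\|_q\le C(\varepsilon+r)r$. For later times this difference is
at most $Cr$. Integration yields, on $D$,
\begin{equation}\label{eq:eta}
 \|\eta_t-\id-tw\|_q\le C(\theta+\varepsilon+r)\,r,\qquad 0\le t\le t_*.
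\end{equation}
The desired value of $\eta_t$ on $D$ is $\sigma_t=\Psi_t^{-1}\circ\Phi_t$. By
\eqref{eq:Psi}, this map is well defined and area-preserving, and
\begin{equation}\label{eq:sigma}
 \|\sigma_t-\id\|_q\le C\varepsilon.
\end{equation}

\emph{3. Schauder's theorem.} For $(w,p)\in\mathcal X_r\times\BB$ put
\[
 T(w,p)=t_*w-\Pi(\eta_{t_*}-\sigma_{t_*})
 =\Pi(\sigma_{t_*}-\id)-\Pi(\eta_{t_*}-\id-t_*w).
\]
By \eqref{eq:eta} and \eqref{eq:sigma},
$\|T(w,p)\|_q\le C\varepsilon+C(\theta+\varepsilon+r)r$. Choose first $\theta$ and $r$,
and then $\varepsilon$, so small that this is at most $r$.

Give $\mathcal X_r$ the topology of $C^{q,1/4}(D)$, in which it is compact and
convex. The maps $\eta_{t_*}$ and $\sigma_{t_*}$ depend continuously on $(w,p)$ in the
uniform norm, by the continuity of the particle maps and of $t_*$. They are bounded in
$C^{q,1/2}(D)$, so by interpolation they are continuous in $C^{q,1/4}(D)$. Hence
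\[
 (w,p)\longmapsto\bigl(T(w,p),\ \cE(\curl Ew,p)\bigr)
\]
is a continuous map of $\mathcal X_r\times\BB$ into itself, and it has a fixed point.
At this point $t_*=1$ by Lemma~\ref{lem:exit}. The equation $T(w,p)=w$ becomes
\begin{equation}\label{eq:projected}
 \Pi e=0,\qquad e=\eta_1-\sigma_1\quad\text{on }D.
\end{equation}

\emph{4. Removal of the projection.} A planar map $\id+f$ preserves area exactly when
$\Div f=-\det Df$. Applied to $\eta_1$ and $\sigma_1$, this gives
\[
 \Div e=\det D(\sigma_1-\id)-\det D(\eta_1-\id),
\]
and therefore $\|\Div e\|_{q-1}\le C(r+\varepsilon)\|e\|_q$. By \eqref{eq:projected},
$e=R\Div e$, so that $\|e\|_q\le C(r+\varepsilon)\|e\|_q$. If $r$ and $\varepsilon$
were chosen small enough, then $e=0$. Thus
\[
 X_1=\Psi_1\circ\sigma_1=\Phi_1\quad\text{on }D.
\]
The initial vorticity $\omega_p+\curl Ew$ belongs to $C^{q-1,1/2}$, so the initial
velocity belongs to $C^{q,1/2}(\T)$.
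\end{proof}

\section{Conclusions}\label{sec:conclusions}

On the flat torus, an arbitrary smooth area-preserving diffeomorphism is reached
exactly by an unforced classical Euler flow, except on a set whose area is as small as
desired (Theorem~\ref{thm:exact}). Smooth Euler geodesics are dense in $L^2$ among all
continuous paths of measure-preserving maps issuing from the identity
(Corollary~\ref{cor:dense}). Both statements rest on the bracket identity
\eqref{eq:bracket} and on Proposition~\ref{prop:realisation}, which converts a choice of
initial vorticity into a prescribed time-dependent harmonic field.

The Surjectivity Problem of \cite{KMS} asks for \eqref{eq:twopoint} at every point, and
in that form it is not resolved here. The strip containing the rows is stirred
violently, and the particle map is not prescribed in it. The construction gives no bound
on the energy as the exceptional area tends to zero, and the geodesics obtained are not
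claimed to be minimising. The exact solutions have any prescribed finite order of
smoothness, whereas the approximate ones are infinitely differentiable. An extension to
other surfaces would require an analogue of Lemma~\ref{lem:hyperbolic} for rows along
closed curves. An extension to three dimensions would require a replacement for the
localisation of concentrated vorticity in Lemma~\ref{lem:blob}.

\end{document}
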